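\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{claim}{Claim}
\newenvironment{cpf}
{\begin{trivlist}\item[]{\em Proof of claim. }}
{$\hfill\diamond$\end{trivlist}}

\DeclareMathOperator{\fhw}{fhw}
\DeclareMathOperator{\sfhw}{sfhw}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\CR}{CR}
\DeclareMathOperator{\HP}{HP}
\newcommand{\A}{\mathbf A}
\newcommand{\B}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}

\title{The container relaxation for homomorphism problems\\
of bounded semantic fractional hypertree width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

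\begin{abstract}
We consider the problem of deciding whether a relational structure $\A$ has a
homomorphism to a structure $\B$, with no bound on the arities. The answer
depends on $\A$ only through its core, which is NP-hard to compute in general.
The problem is known to be solvable in polynomial time if the core has bounded
treewidth or bounded generalized hypertree width. For cores of bounded
fractional hypertree width, the existing methods need quasi-polynomial time.
We prove that polynomial time suffices, and that the core itself can then be
computed in polynomial time. To this end, we define a linear programming
relaxation, the container relaxation, which generalizes the complete edge
relaxation of Del Pia and Khajavirad. It is built on polynomially many sets of
bounded fractional edge cover number, which are found without knowing the core
and contain all bags of its optimal decompositions. Finally, we prove that
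bounded fractional hypertree width of the cores is also necessary for
relaxations of this type to decide the problem.
\end{abstract}

\medskip
\emph{Key words:} Homomorphism problem; Conjunctive queries; Cores; Fractional
hypertree width; Hypergraph acyclicity; Extended formulations.

\section{Introduction}

\paragraph{Problem statement.}
The homomorphism problem is the common form of constraint satisfaction and of
Boolean conjunctive query evaluation~\cite{CM77,Gro07}. A \emph{structure} $\A$
consists of a finite nonempty universe $V$ and, for each symbol $R$ of a finite
signature, a relation $R^{\A}$ on $V$ of positive arity. A \emph{homomorphism}
from $\A$ to a structure $\B$ of the same signature is a map between the
universes that sends each tuple of $R^{\A}$ to a tuple of $R^{\B}$, for every
$R$. We write $\A\to\B$ if one exists, and the problem is to decide whether
$\A\to\B$. The signature is part of the input, relations are given as lists of
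tuples, and $\|\A\|$ denotes the encoding length of $\A$. We assume that every
element of $\A$ occurs in some tuple.

The \emph{hypergraph} $G=(V,E)$ of $\A$ has one edge for the set of entries of
each tuple. The \emph{fractional edge cover number} of $X\subseteq V$ is
\[
\rho^*(X):=\min\Big\{\sum_{e\in E}\gamma(e):\ \gamma\ge0,\
\sum_{e\ni v}\gamma(e)\ge1\ \ \forall v\in X\Big\}.
\]
A \emph{tree decomposition} of $G$ is a tree $T$ with a \emph{bag}
$X_t\subseteq V$ for each vertex $t$, such that each edge of $G$ lies in a bag,
and the bags containing any given node form a nonempty subtree. Its
\emph{width} is $\max_t\rho^*(X_t)$. The minimum width is the \emph{fractional
hypertree width}, denoted by $\fhw(G)$ or $\fhw(\A)$. If $\gamma$ is required to
be integral, one obtains the \emph{generalized hypertree width}. Grohe and
Marx~\cite{GM14} solve the homomorphism problem in time
$(\|\A\|+\|\B\|)^{O(w)}$, given a decomposition of width $w$. For bounded
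$\fhw(\A)$, a decomposition of bounded width can be found in polynomial
time~\cite{Mar10,KLSSX24}.

\paragraph{Cores.}
A \emph{retract} of $\A$ is a substructure $\bC$, induced by some
$W\subseteq V$, for which there is a homomorphism $h:\A\to\bC$ that is the
identity on $W$. A minimal retract is a \emph{core} of $\A$. Two structures are
\emph{equivalent} if each has a homomorphism to the other. It is well known that
equivalent structures have isomorphic cores, and that every endomorphism of a
core is an automorphism~\cite{CM77,Gro07}. Replacing $\A$ by its core does not
change the answer, and it can reduce the width by an arbitrary amount. However,
computing the core is NP-hard.

Dalmau, Kolaitis and Vardi~\cite{DKV02} showed that local consistency solves the
problem in polynomial time whenever the core has bounded treewidth.
Grohe~\cite{Gro07} proved that, for recursively enumerable classes of bounded
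arity, there are no other tractable cases unless $\mathrm{FPT}=\mathrm{W}[1]$.
For unbounded arity, Chen and Dalmau obtained the following result:

\begin{proposition}[\cite{CD05}]\label{prop CD}
If the core of $\A$ has generalized hypertree width at most $k$, then one can
decide whether $\A\to\B$ in time $(\|\A\|+\|\B\|)^{O(k)}$.
\end{proposition}

Their algorithm enforces consistency on all unions of $k$ edges. There are only
polynomially many such unions, and each bag of the unknown decomposition lies in
one of them.

\paragraph{Semantic fractional hypertree width.}
The \emph{semantic fractional hypertree width} $\sfhw(\A)$ is the fractional
hypertree width of the core of $\A$. It can be bounded while the generalized
hypertree width of the core is not. For an example, take as nodes the
$n$-subsets of $\{1,\dots,2n\}$, and for each $i$ let the subsets containing $i$
form an edge. These hypergraphs have $\rho^*(V)=2$ and unbounded generalized
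hypertree width~\cite{GM14}, and giving each edge its own relation symbol turns
them into cores.

A set $X$ with $\rho^*(X)\le k$ is covered by $O(k\log|V|)$ edges, so
Proposition~\ref{prop CD} yields quasi-polynomial time when $\sfhw(\A)$ is
bounded. The question of whether polynomial time is possible was left open by
Chen, Gottlob, Lanzinger and Pichler~\cite{CGLP20}. They obtain polynomial time
under an additional assumption that bounds the VC dimension, in which case the
two widths are bounded on the same classes. They also show, using~\cite{Mar13},
that the problem is fixed-parameter tractable for cores of bounded submodular
width, with a running time that is at least exponential in $\|\A\|$. More
recently, Lanzinger~\cite{Lan26} studied polynomial-time solvability for
patterns with sparse incidence graphs or bounded independence number. Our main
result answers the question with no additional assumption:

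\begin{theorem}\label{th main}
For every integer $k\ge2$ there is a constant $c_k=2^{2^{O(k\log k)}}$ with the
following property. Given $\A$ with $\sfhw(\A)\le k$, one can compute its core
in time $\|\A\|^{c_k}$. Given also $\B$, one can then decide whether $\A\to\B$
in time $(\|\A\|+\|\B\|)^{O(k\log^2k)}$.
\end{theorem}

The algorithm is deterministic, and the hypergraph of $\A$ itself may have
arbitrarily large width. As in~\cite{DKV02,CD05}, the bound on the core is a
promise, and no homomorphism defined on all of $\A$ is returned. Finding one is
NP-hard already when $\B$ is a triangle and $\A$ is a $3$-colorable graph that
contains a triangle.

\paragraph{The complete edge relaxation.}
The form of our relaxation comes from binary polynomial optimization. Del Pia and
Khajavirad~\cite{DK25} relax the multilinear polytope of a hypergraph by taking
the full convex hull description on each maximal edge, with shared variables on
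the overlaps. They call the result the complete edge relaxation, and they
determine when it is exact:

\begin{proposition}[theorem~2 in~\cite{DK25}]\label{prop DK}
The complete edge relaxation of a hypergraph projects onto its multilinear
polytope precisely when the hypergraph is $\alpha$-acyclic.
\end{proposition}

The $\alpha$-acyclic hypergraphs are those whose edges are the bags of a tree
decomposition. Here too, the decomposition is needed
only in the proof of exactness: the relaxation is written down from the list of
sets alone. We can therefore hope to apply it to a decomposition of a core that
we do not know.

\paragraph{The container relaxation.}
For $F\subseteq V$, let $\Sol(F)$ be the set of maps $g$ from $F$ to the
universe of $\B$ with the following property: for every $R$ and every
$a\in R^{\A}$, there is $b\in R^{\B}$ such that $g(a_i)=b_i$ whenever
$a_i\in F$. Given a family $\F\supseteq E$ of subsets of $V$, the
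\emph{container relaxation} $\CR(\A,\B;\F)$ is the polytope defined by
\begin{align*}
& y_{F,g}\ge0 && \forall F\in\F,\ g\in\Sol(F),\\
& \sum_{g\in\Sol(F)}y_{F,g}=1 && \forall F\in\F,\\
& \sum_{\substack{g\in\Sol(F):\\ g|_{F\cap F'}=f}}y_{F,g}
 =\sum_{\substack{g\in\Sol(F'):\\ g|_{F\cap F'}=f}}y_{F',g}
&& \forall F,F'\in\F,\ f\in\Sol(F\cap F').
\end{align*}
Thus each $y_F$ is a probability distribution on $\Sol(F)$, and any two of them
have the same marginal on the intersection. If $\F=E$ and $\B$ has universe
$\{0,1\}$ and full relations, this is the complete edge relaxation up to an
affine change of variables. We say that $\F$ \emph{decides} $\A$ if, for every
$\B$, the polytope $\CR(\A,\B;\F)$ is nonempty exactly when $\A\to\B$. The
\emph{width} of $\F$ is $\max_{F\in\F}\rho^*(F)$. We characterize the power of
families of bounded width:

\begin{theorem}\label{th iff}
The structures of a class are decided by families of uniformly bounded width if
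and only if the class has bounded semantic fractional hypertree width. In this
case, such families can be computed in polynomial time.
\end{theorem}

The main work lies in the last sentence. We must list polynomially many sets of
bounded fractional edge cover number, which we call \emph{containers}, so that
every bag of the core lies in one of them. We cannot simply guess the cover of a
bag, since its support may be unbounded. First, we show that each bag extends to
a set that is fractionally covered by \emph{its own subsets}, all taken from a
fixed family of polynomial size. The proof passes repeatedly to subhypergraphs,
which resembles the node fixing operation of~\cite{DK25}. Second, we show that sets
covered in this way have polynomially many containers.

Several ingredients have precedents. Gluing distributions along an acyclic
hypergraph goes back to Vorob'ev~\cite{Vor62}. Greco and Scarcello~\cite{GS17}
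characterized when local consistency on a \emph{given} family of sets decides a
query, in terms of decompositions of its cores. Adding subsets of edges to a
hypergraph is a standard device for hypertree decompositions~\cite{GMS09}.
Containers for bags were used for induced subgraph problems in~\cite{ACPRT21}.
Our enumeration combines branching in the style of Kleitman and
Winston~\cite{KW82} with iterative reweighting as in~\cite{BG95}. The `only if'
part of Theorem~\ref{th iff} adapts an argument of Atserias, Bulatov and
Dalmau~\cite{ABD07}.

\paragraph{Organization.}
In Section~\ref{sec closed} we prove the structural property of bags, and in
Section~\ref{sec containers} we use it to construct the containers.
Section~\ref{sec sufficient} establishes Theorem~\ref{th main} and the
sufficiency part of Theorem~\ref{th iff}. Section~\ref{sec necessary}
establishes the necessity part.

\section{A new property of decompositions of bounded width}
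\label{sec closed}

Throughout this section, we fix a hypergraph $G=(V,E)$ and an integer $k\ge2$.
Two distinct nodes are \emph{adjacent} if they lie in a common edge. For
$P\subseteq V$, we denote by $N[P]$ the set of nodes that lie in $P$ or are
adjacent to a node of $P$. We denote by $\ind(X)$ the maximum number of pairwise
nonadjacent nodes in $X$. Clearly, $\ind(X)\le\rho^*(X)$.

For $U\subseteq V$, the \emph{subhypergraph} $G_U$ has node set $U$, and its
edges are the nonempty sets $e\cap U$, $e\in E$. Within $U$, adjacency and
$\rho^*$ are the same in $G_U$ as in $G$. We will use the standard fact that, in
a tree decomposition, the bags meeting a connected set of nodes form a subtree.

A \emph{cover} of $Y\subseteq V$ is a finite collection of subsets of $V$ with
positive weights, such that the members containing any given node of $Y$ have
total weight at least one. Its \emph{weight} is the sum of all the weights.

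\begin{definition}[piece]
A \emph{$q$-piece} is an intersection of at most $q$ sets, where at least one of
the sets is an edge, and each of them is either an edge or a set $N[P]$ with
$|P|\le k$.
\end{definition}

\begin{definition}[closed set]
Let $Y\subseteq U\subseteq V$. We say that $Y$ is \emph{$q$-closed in $U$} if it
has a cover of weight at most $q$ whose members are $q$-pieces $d$ satisfying
$d\cap U\subseteq Y$.
\end{definition}

A $q$-closed set is $q'$-closed for all $q'\ge q$, and the union of a
$q_1$-closed set and a $q_2$-closed set is $(q_1+q_2)$-closed. Define
\[
q_0:=1,\qquad q_a:=(32k^2q_{a-1})^{k+1}\quad\text{for } a=1,\dots,k,
\]
so that $q_k=2^{2^{O(k\log k)}}$. We can now state the result of this section.

\begin{theorem}\label{th closed}
Let $U\subseteq V$, and consider a tree decomposition of $G_U$ of width at most
$k$. Then every bag is contained in a set that is $q_k$-closed in $U$.
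\end{theorem}

To prove Theorem~\ref{th closed}, we pass to a subhypergraph by removing one bag
and some branches of the decomposition, in such a way that $\ind(X)$ decreases
for the bags $X$ where it is largest. The next three lemmata enable us to put
the removed nodes back.

\subsection{The pairing operation}

The first lemma discards unwanted nodes from a cover by intersecting its members
in pairs.

\begin{lemma}\label{lem pair}
Let $\gamma$ be a cover of $Y$ by $q$-pieces, of weight at most $w$. Let
$D\subseteq V$, and suppose that each connected component of $G_D$ meets members
of $\gamma$ of total weight at most $1/2$. Then $Y$ has a cover of weight at
most $2w^2$ by $2q$-pieces, each of which is disjoint from $D$ and is contained
in a member of $\gamma$.
\end{lemma}

\begin{proof}
Call an ordered pair $(d,d')$ of members of $\gamma$, possibly equal,
\emph{admissible} if no component of $G_D$ meets both $d$ and $d'$. For each
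admissible pair, take the $2q$-piece $d\cap d'$ with weight
$2\gamma(d)\gamma(d')$. These pieces are disjoint from $D$, and their total
weight is at most $2w^2$.

Let $v\in Y$, and let $\sigma\ge1$ be the weight of the members of $\gamma$
containing $v$. Each such member $d$ lies in an edge, so it meets at most one
component of $G_D$. Hence the members $d'$ for which $(d,d')$ is not admissible
have total weight at most $1/2$. It follows that the new pieces containing $v$
have total weight at least $2\sigma(\sigma-1/2)\ge1$.
\end{proof}

\subsection{Restoring a bag}

\begin{lemma}\label{lem bag}
Consider a tree decomposition $(T,(X_s))$ of $G_U$ of width at most $k$, a
vertex $t$ of $T$, and an integer $q\ge1$. Suppose that, for every vertex $s$,
the set $X_s\setminus X_t$ is contained in a set $Y_s$ that is $q$-closed in
$U\setminus X_t$. Then $X_t$ is contained in a set that is $4k^2q$-closed in
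$U$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a cover of $X_t$ by edges, of weight at most $k$. Place the
weight of each edge $e$ on a vertex of $T$ whose bag contains $e\cap U$, and
root $T$ arbitrarily. As long as the remaining tree carries weight more than
$1/2$, mark a lowest vertex whose remaining subtree carries weight more than
$1/2$, and delete this subtree. The set $M$ of marked vertices satisfies
$|M|\le2k$, and each component of $T-M$ carries weight at most $1/2$.

Let $D:=U\setminus\bigcup_{s\in M}X_s$. The bags meeting a component of $G_D$
form a subtree of $T-M$, and every edge that meets the component has its weight
on this subtree. Thus Lemma~\ref{lem pair} applies. It yields a cover of $X_t$,
of weight at most $2k^2$, by $2$-pieces $d$ with
$d\cap U\subseteq\bigcup_{s\in M}X_s$.

Define $Y:=X_t\cup\bigcup_{s\in M}Y_s$, and note that
$\bigcup_{s\in M}X_s\subseteq Y$. Each $Y_s$ has a cover of weight at most $q$
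by $q$-pieces $d$ with $d\cap U\subseteq Y_s\cup X_t$. Combining these covers,
for $s\in M$, with the above cover of $X_t$, we obtain a cover of $Y$ of weight
at most $2k^2+2kq\le4k^2q$. All its members satisfy $d\cap U\subseteq Y$.
\end{proof}

\subsection{Restoring the branches}

\begin{lemma}\label{lem branches}
Let $U^*\subseteq U\subseteq V$, let $r\ge1$ be an integer, and let $Y$ be
$r$-closed in $U^*$. Suppose that for each component $D$ of
$G_{U\setminus U^*}$ we are given a set $P_D$ with $|P_D|\le k$ and
$N[P_D]\cap D=\emptyset$. Then there are components $D_1,\dots,D_j$, with
$0\le j\le2r$, such that
\[
Y\cap N[P_{D_1}]\cap\dots\cap N[P_{D_j}]
\]
is $6r^2$-closed in $U$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a cover showing that $Y$ is $r$-closed in $U^*$. Let
$D_1,\dots,D_j$ be the components of $G_{U\setminus U^*}$ that meet members of
$\gamma$ of total weight more than $1/2$. Since a piece meets at most one
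component, we have $j\le2r$. Let $Z:=\bigcap_{i\le j}N[P_{D_i}]$, where $Z:=V$
if $j=0$.

Replace each member $d$ of $\gamma$ by $d\cap Z$. This gives a cover of
$Y\cap Z$ by $3r$-pieces, of weight at most $r$. Its members are disjoint from
$D_1,\dots,D_j$, and every other component meets members of total weight at most
$1/2$. By Lemma~\ref{lem pair}, the set $Y\cap Z$ has a cover of weight at most
$2r^2$ by $6r$-pieces $d'$, each disjoint from $U\setminus U^*$ and contained in
some $d\cap Z$. We conclude that
$d'\cap U\subseteq d\cap U^*\cap Z\subseteq Y\cap Z$.
\end{proof}

\subsection{Proof of the property}

\begin{proof}[Proof of Theorem~\ref{th closed}]
We prove the following statement by induction on $a=0,\dots,k$, simultaneously
for all $U\subseteq V$.
\begin{quote}
If $(T,(X_s))$ is a tree decomposition of $G_U$ of width at most $k$, and
$\ind(X_s)\le a$ for all $s$, then every bag is contained in a set that is
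$q_a$-closed in $U$.
\end{quote}
The case $a=k$ is the theorem. If $a=0$, all bags are empty and there is nothing
to prove. So let $a\ge1$, fix $U$ and the decomposition, and set
$r:=4k^2q_{a-1}$. By a second induction, on $b=0,\dots,a$, we show:
\begin{equation}\label{eq inner}
\begin{gathered}
\text{every subset $S$ of a bag with $\ind(S)\le b$}\\
\text{is contained in a set that is $(8r)^{b+1}$-closed in $U$.}
\end{gathered}
\end{equation}
This suffices because $(8r)^{a+1}\le q_a$. If $b=0$, then $S=\emptyset$.
Henceforth, let $b\ge1$ and fix $S$.

\smallskip
\textbf{The subtree.}
For an edge $ss'$ of $T$, denote by $T(s,s')$ the component of $T-ss'$ that
contains $s'$. A \emph{guard} of the ordered pair $(s,s')$ is a set
$P\subseteq U$ with $|P|\le k$ such that
\begin{itemize}
\item[(i)] $P$ is disjoint from all bags of $T(s,s')$, and
\item[(ii)] either $S\subseteq N[P]$, or $P=\{u\}$ for some $u\in S$.
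\end{itemize}
Call a nonempty subtree of $T$ \emph{guarded} if all its bags contain $S$, and
$(s,s')$ has a guard for every edge $ss'$ with $s$ inside and $s'$ outside the
subtree.

The subtree formed by all bags containing $S$ is guarded. Indeed, if $ss'$
leaves it, then some $u\in S$ lies in $X_s\setminus X_{s'}$, and $\{u\}$ is a
guard. Let $T^*$ be an inclusionwise minimal guarded subtree, let $U^*$ be the
union of its bags, and let $t$ be any vertex of $T^*$.

\begin{claim}\label{cl drop}
For every vertex $s$ of $T^*$, we have $\ind(X_s\setminus X_t)\le a-1$.
\end{claim}

\begin{cpf}
Suppose that $P\subseteq X_s\setminus X_t$ consists of $a$ pairwise nonadjacent
nodes. Then $s\ne t$; let $t'$ be the neighbor of $t$ on the path to $s$. Since
$\ind(X_s)\le a$, we have $S\subseteq X_s\subseteq N[P]$. Since $P$ lies in
$X_s$ and is disjoint from $X_t$, it is disjoint from all bags of $T(t',t)$.
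Hence $P$ is a guard of $(t',t)$. It follows that the component of $T^*-tt'$
containing $t'$ is guarded, which contradicts the minimality of $T^*$.
\end{cpf}

\begin{claim}\label{cl Y}
The set $S$ is contained in a set $Y$ that is $r$-closed in $U^*$.
\end{claim}

\begin{cpf}
The bags of $T^*$ form a tree decomposition of $G_{U^*}$: if
$e\cap U\subseteq X_p$, then $e\cap U^*$ lies in the bag of the vertex of $T^*$
closest to $p$. Consequently, the sets $X_s\setminus X_t$, for $s$ in $T^*$,
form a tree decomposition of $G_{U^*\setminus X_t}$ of width at most $k$. By
Claim~\ref{cl drop} and the induction hypothesis on $a$, each of them is
contained in a set that is $q_{a-1}$-closed in $U^*\setminus X_t$. Since
$S\subseteq X_t$, the claim follows from Lemma~\ref{lem bag}, applied to $U^*$
and $T^*$.
\end{cpf}

\textbf{The closed set.}
Let $D$ be a component of $G_{U\setminus U^*}$. The bags meeting $D$ form a
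subtree disjoint from $T^*$, so they all belong to $T(s,s')$ for one edge $ss'$
leaving $T^*$. Let $P_D$ be a guard of $(s,s')$. By~(i), no bag meets both $P_D$
and $D$, and hence $N[P_D]\cap D=\emptyset$. By Lemma~\ref{lem branches}, there
are components $D_1,\dots,D_j$, with $j\le2r$, such that
$Y':=Y\cap\bigcap_{i\le j}N[P_{D_i}]$ is $6r^2$-closed in $U$. Since
$S\subseteq Y$, we have
\[
S\subseteq Y'\cup\bigcup_{i\le j}\big(S\setminus N[P_{D_i}]\big).
\]
By~(ii), each set $S\setminus N[P_{D_i}]$ is either empty or equal to
$S\setminus N[\{u\}]$ for some $u\in S$. In both cases it has at most $b-1$
pairwise nonadjacent nodes. By the induction hypothesis on $b$, it is contained
in a set that is $(8r)^b$-closed in $U$. Taking the union of these sets with
$Y'$, and using $6r^2+2r(8r)^b\le(8r)^{b+1}$, we obtain~\eqref{eq inner}.
\end{proof}

\section{Containers for the bags}
\label{sec containers}

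In this section, we construct the family on which the container relaxation is
built. The construction relies on a single property of retracts, which can be
stated in terms of the hypergraph.

\begin{definition}[flat set]
A set $W\subseteq V$ is \emph{flat} in $G=(V,E)$ if, for every edge $e$ that
meets $W$, there is an edge $e'$ with $e\cap W\subseteq e'\subseteq W$.
\end{definition}

\begin{theorem}\label{th containers}
Let $k\ge2$ and $K:=q_k+1$. Given $G=(V,E)$, one can compute in time
$(|V|+|E|)^{O(kK^2)}$ a family $\F_k(G)\supseteq E$ of width at most $8K^2$ with
the following property. For every flat set $W$ and every tree decomposition of
$G_W$ of width at most $k$, each bag is contained in a member of $\F_k(G)$.
\end{theorem}

To prove Theorem~\ref{th containers}, we use the following lemma. The idea is
that, when a set $Y$ is covered by its own subsets, both answers to the question
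``is $v$ in $Y$?'' reveal information about the cover.

\begin{lemma}\label{lem search}
Let $\D$ be a family of $m\ge1$ subsets of $V$, and let $K\ge1$ be an integer.
In time $m^{2K}(m+|V|+K)^{O(1)}$, one can list at most $m^{2K}$ subsets of $V$
such that:
\begin{itemize}
\item[(i)] every listed set has a cover of weight at most $8K^2$ by members of
$\D$;
\item[(ii)] if a nonempty set $Y$ has a cover of weight at most $K$ by members
of $\D$ that are subsets of $Y$, then $Y$ is contained in a listed set.
\end{itemize}
\end{lemma}

\begin{proof}
We explore a binary search tree. A state consists of a set $Q\subseteq V$,
nonnegative integer weights $\omega$ on $\D$ with positive sum $\omega(\D)$, and
a number $\theta$. Initially $Q=V$, $\omega\equiv1$, and $\theta=1$. In a given
state, define
\[
p(v):=\frac{1}{\omega(\D)}\sum_{d\ni v}\omega(d),\qquad v\in V.
\]
If $p(v)\ge1/(8K^2)$ for all $v\in Q$, we list $Q$ and end this branch. The
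weights $8K^2\omega/\omega(\D)$ then prove~(i). Otherwise, we take the first
$v\in Q$ with $p:=p(v)<1/(8K^2)$, and we create the following children:
\begin{itemize}
\item \emph{Rejection.} Remove $v$ from $Q$, set $\omega(d):=0$ for all
$d\ni v$, and multiply $\theta$ by $1-p$.
\item \emph{Acceptance}, only if $p>0$. Multiply $\omega(d)$ by
$\lceil1/(Kp)\rceil$ for all $d\ni v$, and multiply $\theta$ by $p$.
\end{itemize}
A child with $\theta<m^{-2K}$ is discarded. Note that a rejection multiplies
$\omega(\D)$ by $1-p>0$, and an acceptance multiplies it by at most $1+1/K$.

The values of $\theta$ at the leaves sum to at most one, so there are at most
$m^{2K}$ leaves. A branch contains at most $|V|$ rejections and, since $p<1/2$,
at most $2K\log_2m$ acceptances. In particular, $\omega(\D)\le m^{2K+1}$
throughout, and the bound on the running time follows.

It remains to prove~(ii). Normalizing the cover of $Y$, we obtain a probability
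distribution $\pi$ on $\D$, supported on subsets of $Y$, with
$\sum_{d\ni v}\pi(d)\ge1/K$ for every $v\in Y$. Follow the branch that accepts
$v$ if $v\in Y$ and rejects it otherwise. Along this branch we have
$Y\subseteq Q$, and every set in the support of $\pi$ keeps a positive weight.
In particular, $p>0$ whenever we need to accept. Consider the potential
\[
\Phi:=\sum_{d:\,\pi(d)>0}\pi(d)\ln\frac{\omega(\D)}{\omega(d)},
\]
which is nonnegative and initially equals $\ln m$. A rejection leaves the
weights on the support of $\pi$ unchanged, so it changes $\Phi$ by
$\ln(1-p)\le\frac1{2K}\ln(1-p)$. An acceptance changes $\Phi$ by at most
\[
\frac1K-\frac1K\ln\frac1{Kp}
=\frac1{2K}\Big(\ln p+2+\ln(K^2p)\Big)\le\frac1{2K}\ln p,
\]
where we used $K^2p<1/8$ and $\ln8>2$. Therefore
$0\le\Phi\le\ln m+\frac1{2K}\ln\theta$ after each step, that is,
$\theta\ge m^{-2K}$. Hence the branch is never discarded, and it ends by listing
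a superset of $Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th containers}]
Let $\D$ be the family of all $K$-pieces. It has at most
$(|E|+(|V|+1)^k)^K$ members. Let $\F_k(G)$ consist of $E$ and of the sets listed
in Lemma~\ref{lem search}. The running time is as claimed. Since every piece
lies in an edge, part~(i) of the lemma shows that the width is at most $8K^2$.

Let $W$ be flat, and let $X$ be a nonempty bag of a tree decomposition of $G_W$
of width at most $k$. By Theorem~\ref{th closed}, $X$ is contained in a set
$Y\subseteq W$ that has a cover of weight at most $q_k$ by $q_k$-pieces $d$ with
$d\cap W\subseteq Y$. We may assume that all these pieces meet $W$. For each of
them, choose an edge $e\supseteq d$, and an edge $e'$ with
$e\cap W\subseteq e'\subseteq W$. Then $d\cap W=d\cap e'$ is a $K$-piece. Hence
the sets $d\cap W$ form a cover of $Y$ by members of $\D$ that are subsets of
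$Y$. By part~(ii) of Lemma~\ref{lem search}, some member of $\F_k(G)$ contains
$Y$, and thus $X$.
\end{proof}

\section{Sufficiency of bounded semantic width}
\label{sec sufficient}

In this section, we show that one container relaxation is exact for all retracts
of small width at once. Let $\bC$ be a retract of $\A$, with retraction $h$.
Every homomorphism $\varphi:\bC\to\B$ extends to the homomorphism
$\varphi\circ h:\A\to\B$, so $\varphi|_e\in\Sol(e)$ for each edge $e$ of $\bC$.
We associate with $\varphi$ a binary vector, indexed by the pairs $(e,g)$ with
$e$ an edge of $\bC$ and $g\in\Sol(e)$, whose entry is one if $\varphi|_e=g$.
The \emph{homomorphism polytope} $\HP(\bC,\B)$ is the convex hull of these
vectors.

\begin{theorem}\label{th sufficiency}
Let $\A$ be a structure with hypergraph $G$, let $k\ge2$, and let $K:=q_k+1$.
For every $\B$, the system defining $\CR(\A,\B;\F_k(G))$ can be constructed in
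time $(\|\A\|+\|\B\|)^{O(kK^2)}$. For every retract $\bC$ of $\A$ with
$\fhw(\bC)\le k$, the projection of this polytope onto the variables $y_{e,g}$,
where $e$ is an edge of $\bC$, equals $\HP(\bC,\B)$.
\end{theorem}

The size of the relaxation is controlled by the following consequence of
Shearer's inequality, due to Grohe and Marx.

\begin{proposition}[\cite{GM14}]\label{prop GM}
If $\rho^*(F)\le w$, then $|\Sol(F)|\le\|\B\|^w$, and $\Sol(F)$ can be listed in
time $(\|\A\|+\|\B\|)^{w+O(1)}$.
\end{proposition}

The next lemma connects retracts to flat sets.

\begin{lemma}\label{lem flat}
Let $\bC$ be a retract of $\A$ with universe $W$. Then $W$ is flat in $G$, and
$\fhw(\bC)=\fhw(G_W)\le\fhw(\A)$.
\end{lemma}

\begin{proof}
Let $h$ be the retraction. For every edge $e$ of $G$, the set $h(e)$ is an edge
of $\bC$, and $e\cap W\subseteq h(e)\subseteq W$. Hence $W$ is flat. Moreover,
the edges of $\bC$ are edges of $G_W$, so the two hypergraphs have the same
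maximal edges, and thus the same fractional hypertree width. The inequality
follows by intersecting the bags of a decomposition of $G$ with $W$.
\end{proof}

In particular, $\sfhw(\A)\le k$ holds whenever $\A$ is equivalent to some
structure of fractional hypertree width at most $k$.

\begin{proof}[Proof of Theorem~\ref{th sufficiency}]
The bound on the running time follows from Theorem~\ref{th containers} and
Proposition~\ref{prop GM}. Let $W$ be the universe of $\bC$, and let $h$ be the
retraction. If $\varphi:\bC\to\B$ is a homomorphism, then concentrating each
$y_F$ on $(\varphi\circ h)|_F$ gives a point of the relaxation. Hence the
projection contains $\HP(\bC,\B)$.

For the reverse inclusion, we glue along a tree, as in the sufficiency part of
Proposition~\ref{prop DK}. Let $y$ be a point of the relaxation. By
Lemma~\ref{lem flat}, the set $W$ is flat and $G_W$ has a tree decomposition
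$(T,(X_t))$ of width at most $k$. By Theorem~\ref{th containers}, each $X_t$ is
contained in some $F_t\in\F_k(G)$. Let $\mu_t$ be the marginal of $y_{F_t}$ on
$X_t$; it is supported on $\Sol(X_t)$. For any $s,t$, the distributions $\mu_s$
and $\mu_t$ have the same marginal on $X_s\cap X_t\subseteq F_s\cap F_t$.

We root $T$ and sample a random map $\varphi$ on $W$. On the root bag, we use
the distribution of that bag. We then treat each vertex $t$ after its parent
$s$, sampling the values on $X_t\setminus X_s$ from $\mu_t$ conditioned on the
values already chosen on $X_t\cap X_s$. The nodes of $X_t\setminus X_s$ occur in
no bag treated earlier, so $\varphi$ is well defined. By induction,
$\varphi|_{X_t}$ has distribution $\mu_t$ for every $t$.

The entries of each tuple of $\bC$ lie in a common bag, so $\varphi$ is a
homomorphism from $\bC$ to $\B$ with probability one. Finally, let $e$ be an
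edge of $\bC$, with $e\subseteq X_t$. The distribution of $\varphi|_e$ is the
marginal of $y_{F_t}$ on $e$, which equals $y_e$. Therefore the projection of
$y$ belongs to $\HP(\bC,\B)$.
\end{proof}

We are now in a position to prove the main result.

\begin{proof}[Proof of Theorem~\ref{th main}]
Apply Theorem~\ref{th sufficiency} with $\bC$ a core of $\A$. For every
structure $\B'$, the polytope $\CR(\A,\B';\F_k(G))$ is nonempty if and only if
$\bC\to\B'$, that is, if and only if $\A\to\B'$. Thus $\F_k(G)$ decides $\A$,
and linear programming tests whether $\A\to\B'$ in time
$(\|\A\|+\|\B'\|)^{O(kK^2)}$.

To compute the core, start with $\B':=\A$, and consider the elements $v\in V$
one at a time. If $\A\to\B'-v$, where $\B'-v$ is the substructure induced by the
elements other than $v$, replace $\B'$ by $\B'-v$. The final $\B'$ is equivalent
to $\A$. It has no homomorphism to any $\B'-v$, since otherwise $v$ would have
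been deleted. Hence $\B'$ is isomorphic to the core of $\A$. This takes time
$\|\A\|^{O(kK^2)}$, and $kK^2=2^{2^{O(k\log k)}}$.

By~\cite{KLSSX24}, given a hypergraph of fractional hypertree width at most $k$,
one can find a tree decomposition of width $O(k\log^2k)$ in time
$(|V|+|E|)^{k+O(1)}$. We apply this to the core, and then run the algorithm
of~\cite{GM14} on the core and $\B$.
\end{proof}

The first paragraph of this proof, together with Theorem~\ref{th containers},
also proves the `if' part and the last sentence of Theorem~\ref{th iff}.

\section{Necessity of bounded semantic width}
\label{sec necessary}

In this section, we complete the proof of Theorem~\ref{th iff} by showing the
following:

\begin{theorem}\label{th necessity}
If $\A$ is decided by a family $\F$ of width at most $w$, then
$\sfhw(\A)\le3w+6$.
\end{theorem}

We use the next lemma, whose proof is the usual recursion on balanced
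separators; see~\cite{GM14}. For a set $D$ of nodes, we write
$N(D):=N[D]\setminus D$.

\begin{lemma}\label{lem haven}
Let $H$ be a hypergraph with node set $W$, and suppose that $\fhw(H)>3\ell+3$.
Then one can assign to every $X\subseteq W$ with $\rho^*(X)\le\ell$ a component
$\beta(X)$ of $H_{W\setminus X}$, such that $\beta(X')\subseteq\beta(X)$
whenever $X\subseteq X'$.
\end{lemma}

\begin{proof}
It suffices to find nonnegative edge weights such that, for every $X$ with
$\rho^*(X)\le\ell$, some component of $H_{W\setminus X}$ meets edges carrying
more than half of the total weight. This component is unique, since an edge
meets at most one component, and taking it as $\beta(X)$ gives the required
inclusions.

Suppose that there are no such weights. We show, by induction on $|D|$, that if
$D$ is nonempty and connected and $\rho^*(N(D))\le2\ell+2$, then $H_{N[D]}$ has
a tree decomposition of width at most $3\ell+3$ with a bag containing $N(D)$.
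Applied to the components of $H$, this contradicts the assumption.

Let $\gamma$ be a cover of $N(D)$ by edges, of weight at most $2\ell+2$. There
is a set $X$ with $\rho^*(X)\le\ell$ such that each component of
$H_{W\setminus X}$ meets edges of $\gamma$ of total weight at most $\ell+1$.
Choose $v\in D$, let $X':=X\cup\{v\}$, and consider a component $D'$ of
$H_{D\setminus X'}$. The nodes of $N(D')\setminus X'$ lie in $N(D)$, and in the
component of $H_{W\setminus X}$ that contains $D'$. Hence
$\rho^*(N(D'))\le\rho^*(X')+\ell+1\le2\ell+2$, and the induction hypothesis
applies to $D'$. Take the new bag $N(D)\cup(X'\cap D)$, whose fractional edge
cover number is at most $3\ell+3$. It contains every $N(D')$. Joining it, for
each $D'$, to the bag containing $N(D')$ gives the required decomposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th necessity}]
Let $\bC$ be a core of $\A$, with universe $W$, hypergraph $H$, and retraction
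$h$. Suppose that $\fhw(H)>3w+6$. Call $X\subseteq W$ \emph{small} if
$\rho^*(X)\le w+1$ in $H$, and let $\beta$ be given by Lemma~\ref{lem haven}
with $\ell=w+1$. We construct $\B$ such that $\A\not\to\B$ and $\CR(\A,\B;\F)$
is nonempty.

\smallskip
\textbf{The structure.}
Let $\Gamma$ be the graph on $W$ whose edges are the adjacent pairs of $H$, and
let $\delta(v)$ be the set of its edges at $v$. Fix $v_0\in\beta(\emptyset)$. A
vector $x\in\mathbb F_2^{E(\Gamma)}$ is \emph{correct at $v$} if its sum over
$\delta(v)$ is $1$ in the case $v=v_0$, and $0$ otherwise. The elements of $\B$
are the pairs $x[v]:=(v,x|_{\delta(v)})$ with $x$ correct at $v$. The relation
$R^{\B}$ consists of the tuples $(x[a_1],\dots,x[a_r])$ such that
$a\in R^{\bC}$ and $x$ is correct at $a_1,\dots,a_r$.

Suppose that $\varphi:\bC\to\B$ is a homomorphism. Its first coordinate is an
endomorphism of $\bC$, and hence an automorphism. Composing with the inverse of
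this automorphism, we may assume that $\varphi(v)=(v,\xi_v)$ for all $v$.
Adjacent nodes $u,v$ lie in a common tuple, so $\xi_u$ and $\xi_v$ agree on the
edge $uv$. Summing all entries of all $\xi_v$ then gives $0=1$ in $\mathbb F_2$.
Hence $\bC\not\to\B$, and $\A\not\to\B$.

\smallskip
\textbf{The fractional point.}
For $u\in\beta(\emptyset)$, let $\Omega_u$ be the set of vectors that are
incorrect at $u$ and correct at all other nodes. It is nonempty, as it contains
the incidence vector of a path from $v_0$ to $u$. For a small set $X$, let
$\mu_X$ be the distribution of $(x[v])_{v\in X}$, where $x$ is uniform in
$\Omega_u$ and $u\in\beta(X)$. This distribution does not depend on $u$. Indeed,
adding the incidence vector of a path from $u$ to $u'$ inside $\beta(X)$ is a
bijection from $\Omega_u$ to $\Omega_{u'}$ that preserves $x[v]$ for all
$v\in X$. By the inclusions in Lemma~\ref{lem haven}, it follows that $\mu_X$ is
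the marginal of $\mu_{X'}$ whenever $X\subseteq X'$ are small.

Let $F\in\F$. Since $h$ maps edges of $G$ to edges of $H$, we have
$\rho^*(h(F))\le w$ in $H$. Define $y_F$ as the distribution of the map
$v\mapsto x[h(v)]$, $v\in F$, under $\mu_{h(F)}$. To see that $y_F$ is supported
on $\Sol(F)$, consider a tuple $a\in R^{\A}$ with set of entries $e$. The set
$h(F\cup e)$ is small, so every map in the support of $y_F$ arises from a vector
$x$ that is also correct on $h(e)$. The tuple $(x[h(a_1)],\dots,x[h(a_r)])$ then
belongs to $R^{\B}$, as required. Finally, the marginals of $y_F$ and $y_{F'}$
on $F\cap F'$ are both obtained in the same way from $\mu_{h(F\cap F')}$. Hence
$y\in\CR(\A,\B;\F)$, and $\F$ does not decide $\A$.
\end{proof}

We close with two questions. The exponent $c_k$ in Theorem~\ref{th main} is
doubly exponential because of the nested induction in Theorem~\ref{th closed},
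and we do not know whether it can be made polynomial in $k$. We also leave open
whether Theorem~\ref{th main} extends to cores of bounded submodular width.
Since that condition is strictly weaker than bounded fractional hypertree
width~\cite{Mar13}, Theorem~\ref{th necessity} shows that container relaxations
of bounded width cannot provide such an extension.

\begin{thebibliography}{99}

\bibitem{ACPRT21}
T.~Abrishami, M.~Chudnovsky, M.~Pilipczuk, P.~Rz{\c a}{\.z}ewski, and
S.~Thomass\'e.
Induced subgraphs of bounded treewidth and the container method.
In \emph{Proceedings of SODA}, 2021.

\bibitem{ABD07}
A.~Atserias, A.~Bulatov, and V.~Dalmau.
On the power of $k$-consistency.
In \emph{Proceedings of ICALP}, 2007.

\bibitem{BG95}
H.~Br\"onnimann and M.T. Goodrich.
Almost optimal set covers in finite VC-dimension.
\emph{Discrete \& Computational Geometry}, 14:463--479, 1995.

\bibitem{CM77}
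A.K. Chandra and P.M. Merlin.
Optimal implementation of conjunctive queries in relational data bases.
In \emph{Proceedings of STOC}, 1977.

\bibitem{CD05}
H.~Chen and V.~Dalmau.
Beyond hypertree width: Decomposition methods without decompositions.
In \emph{Proceedings of CP}, LNCS 3709, pages 167--181, 2005.

\bibitem{CGLP20}
H.~Chen, G.~Gottlob, M.~Lanzinger, and R.~Pichler.
Semantic width and the fixed-parameter tractability of constraint satisfaction
problems.
In \emph{Proceedings of IJCAI}, 2020. arXiv:2007.14169.

\bibitem{DKV02}
V.~Dalmau, Ph.G. Kolaitis, and M.Y. Vardi.
Constraint satisfaction, bounded treewidth, and finite-variable logics.
In \emph{Proceedings of CP}, 2002.

\bibitem{DK25}
A.~Del~Pia and A.~Khajavirad.
The complete edge relaxation for binary polynomial optimization.
arXiv:2507.12831, 2025.

\bibitem{GMS09}
G.~Gottlob, Z.~Mikl\'os, and T.~Schwentick.
Generalized hypertree decompositions: NP-hardness and tractable variants.
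\emph{Journal of the ACM}, 56(6), 2009.

\bibitem{GS17}
G.~Greco and F.~Scarcello.
The power of local consistency in conjunctive queries and constraint
satisfaction problems.
\emph{SIAM Journal on Computing}, 46(3), 2017.

\bibitem{Gro07}
M.~Grohe.
The complexity of homomorphism and constraint satisfaction problems seen from
the other side.
\emph{Journal of the ACM}, 54(1), 2007.

\bibitem{GM14}
M.~Grohe and D.~Marx.
Constraint solving via fractional edge covers.
\emph{ACM Transactions on Algorithms}, 11(1):4:1--4:20, 2014.

\bibitem{KW82}
D.J. Kleitman and K.J. Winston.
On the number of graphs without 4-cycles.
\emph{Discrete Mathematics}, 41:167--172, 1982.

\bibitem{KLSSX24}
V.~Korchemna, D.~Lokshtanov, S.~Saurabh, V.~Surianarayanan, and J.~Xue.
Efficient approximation of fractional hypertree width.
arXiv:2409.20172, 2024.

\bibitem{Lan26}
M.~Lanzinger.
FPT iff PTIME for homomorphism problems on sparse-incidence and
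bounded-independence patterns.
arXiv:2609.21840, 2026.

\bibitem{Mar10}
D.~Marx.
Approximating fractional hypertree width.
\emph{ACM Transactions on Algorithms}, 6(2), 2010.

\bibitem{Mar13}
D.~Marx.
Tractable hypergraph properties for constraint satisfaction and conjunctive
queries.
\emph{Journal of the ACM}, 60(6), 2013.

\bibitem{Vor62}
N.N. Vorob'ev.
Consistent families of measures and their extensions.
\emph{Theory of Probability and Its Applications}, 7(2):147--163, 1962.

\end{thebibliography}

\end{document}
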